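\documentclass[11pt]{article}
\usepackage[margin=.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bH}{\mathbb H}
\newcommand{\bd}{\mathbf d}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fC}{\mathfrak C}
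\newcommand{\fD}{\mathfrak D}
\newcommand{\ri}{\mathrm i}
\newcommand{\rd}{\,\mathrm d}
\newcommand{\rM}{\mathrm M}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\spec}{\mathrm{spec}}
\newcommand{\distr}{\mathrm{distr}^*}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title{Berry's Conjecture for Individual Eigenvectors\\ of Random Graphs of Finite Cone Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider configuration models whose universal cover has finite cone type, including random lifts and random biregular graphs. We show that, away from finitely many energies, every non-planted eigenvector with eigenvalue in the spectrum of the cover converges locally to the Gaussian wave of variance exactly one. Regular band edges are included. Dembo and McKenzie obtained Gaussian limits of unspecified variance for an eigenvector sampled from a spectral window, by classifying typical processes with a prescribed covariance. We show that the covariance need not be prescribed.

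In the bulk, variance one holds for all almost eigenvectors with error $o(1/\log N)$. This scale is optimal, and the statement is new even for random regular graphs. The proof uses no local law. It rests on an entropy inequality with polylogarithmic error, which detects mass on small sets of vertices.
\end{abstract}

\section{Introduction}
Berry's conjecture \cite{Berry} says that an eigenfunction of a chaotic system, observed near a random point, looks like a Gaussian wave. For a unit eigenvector $\psi$ of a sparse graph on $N$ vertices, it makes three predictions. The entries of $\sqrt N\psi$ near a random vertex are jointly Gaussian. Their covariance is proportional to the imaginary part of the Green's function of the universal cover. Finally, their variance is one, so that no mass hides on a vanishing fraction of the vertices. We prove all three for the model of Dembo and McKenzie \cite{DM}.

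\begin{dfn}
An \emph{expanding degree matrix} is an irreducible matrix $\bd$ of nonnegative integers, indexed by finitely many \emph{types}, such that all row sums are at least $2$, some row sum is at least $3$, and $\alpha_i\bd_{ij}=\alpha_j\bd_{ji}$ for a probability vector $\alpha$. The graph $\cG\sim\cG(N,\bd)$ is uniform among simple graphs on $\bigsqcup_iV_i$, $|V_i|=\alpha_iN$, in which each vertex of $V_i$ has $\bd_{ij}$ neighbors in $V_j$. Its universal cover, with the types retained, is denoted by $\cT$.
\end{dfn}

We let $N\to\infty$ through values for which such graphs exist. The adjacency operator $A$ preserves the space of \emph{planted} vectors, those constant on each $V_i$. Vectors orthogonal to this space are called \emph{new}. For a function $x$ on $\cG$, let $\distr(x)$ be the law of $x\circ\varpi$, where $\varpi:\cT\to\cG$ is a uniformly random type-preserving covering map. This law is \emph{invariant}, meaning invariant under the type-preserving automorphisms of $\cT$. We write $\bE_o$ for expectation combined with an average over a root $o$ which has type $i$ with probability $\alpha_i$.

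For $z=\lambda+\ri\eta\in\bC^+$, let $G=(A_\cT-z)^{-1}$ and $m(z)=\bE_oG_{oo}$. For $w\sim v$, let $\zeta_{wv}=G^{(v)}_{ww}$, where $G^{(v)}$ is the Green's function with $v$ removed. The finitely many functions $G_{vv}$ and $\zeta_{wv}$ are algebraic \cite[Section 6]{ABS}. Hence the set $\fS$ of real points near which one of them is unbounded is finite, and they extend continuously to $\bR\setminus\fS$. The set $\fS$ contains the eigenvalues of $A_\cT$. We write $\spec=\spec(A_\cT)$. The finite set $\fD$ excluded in \cite{DM} consists of the points of $\spec$ which lie in $\fS$ or satisfy $\im m=0$. We call $\spec\setminus\fD$ the \emph{bulk}.

\begin{dfn}
For $z\in\bC^+$, let $\Psi^z$ be the centered Gaussian process on $\cT$ with covariance $\im G(z)/\im m(z)$. For $\lambda\in\spec\setminus\fS$, the \emph{Gaussian wave} $\Psi^\lambda$ is the limit in law of $\Psi^z$ as $z\to\lambda$.

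A vertex is \emph{branching} if its degree is at least $3$. Two branching vertices are \emph{consecutive} if the path between them contains no other. We call $\lambda$ \emph{split} if the branching types can be divided into two nonempty classes such that, for consecutive $v,v'$, the variables $\Psi^\lambda_v,\Psi^\lambda_{v'}$ are proportional when $v,v'$ are in the same class and uncorrelated otherwise. The set of split energies is denoted by $\fC$.
\end{dfn}

By Lemma \ref{lem:boundary}, the limit exists even at band edges, $\bE_o(\Psi_o^\lambda)^2=1$, and $\fC$ is finite. If all degrees are at least $3$, then $\fC\subseteq\{0\}$, and $\fC$ is empty unless the graph of types is bipartite.

Backhausz and Szegedy \cite{BS} proved that the almost eigenvectors of a random regular graph are close to $\sigma\Psi^\lambda$ for some $\sigma\in[0,1]$. Dembo and McKenzie \cite{DM} treated biregular graphs in the same sense. For general $\bd$, their result concerns a randomly chosen eigenvector, or a random superposition, from a window in the bulk, again with $\sigma$ undetermined. For exact eigenvectors of random regular graphs, $\sigma=1$ was proved by He, Huang and Yau \cite{HHY} for finitely many extreme eigenvalues, and by He, Huang and Wang \cite{HHW} on compact subsets of the bulk. Both proofs use local laws. For random lifts of minimum degree three, Huang and Xu \cite{HX} proved a local law and the bound $\|\psi\|_\infty\le(\log N)^C/\sqrt N$ away from the singular energies.

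Our main result is the following. Here $B_k$ is the ball of radius $k$ around a fixed vertex of $\cT$.

\begin{thm}\label{thm:main}
Fix an expanding degree matrix $\bd$, a compact set $\cK\subset\spec\setminus(\fS\cup\fC)$, $k\ge1$ and $\epsilon>0$. There is $\delta>0$ such that, with probability $1-o(1)$ over $\cG\sim\cG(N,\bd)$, the following hold simultaneously for all $\lambda\in\cK$ and all new unit vectors $\psi$.
\begin{enumerate}[\rm(1)]
\item If $\|(A-\lambda)\psi\|\le\delta$, then on $B_k$ the law $\distr(\sqrt N\psi)$ is within L\'evy--Prokhorov distance $\epsilon$ of $\sigma\Psi^\lambda$, for some $\sigma\in[0,1]$.
\item If $\|(A-\lambda)\psi\|\le\delta/\log^2N$, then on $B_k$ it is within $2$-Wasserstein distance $\epsilon$ of $\Psi^\lambda$ itself.
\item If $\cK$ lies in the bulk, the conclusion of {\rm(2)} holds whenever $\|(A-\lambda)\psi\|\le\delta/\log N$.
\end{enumerate}
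\end{thm}

In particular, (2) applies to every new eigenvector with eigenvalue in $\cK$. For the $d$-regular model, $\fS$ and $\fC$ are empty. Moreover, by \cite{HY}, there is $c>0$ such that with probability $1-o(1)$ all new eigenvalues have modulus at most $2\sqrt{d-1}+N^{-c}$. This gives a statement with no restriction on the energy.

\begin{cor}
Fix $d\ge3$ and $k$. With probability $1-o(1)$, for every unit eigenvector $\psi\perp\mathbf 1$ of a random $d$-regular graph, $\distr(\sqrt N\psi)$ is within $2$-Wasserstein distance $o(1)$ of $\Psi^\lambda$ on $B_k$. Here $\lambda$ is the point of $[-2\sqrt{d-1},2\sqrt{d-1}]$ nearest to the eigenvalue.
\end{cor}

Unlike \cite{HHY,HHW}, we do not study the joint law of several eigenvectors, and we give no rate of convergence.

\subsection{Key entropy inequality}
An invariant process is \emph{typical} if, for every weak neighborhood of its law, the probability that $\cG(N,\bd)$ carries a function $x$ with $\distr(x)$ in that neighborhood does not tend to zero. This includes the typical processes of \cite{DM}. The main theorem of \cite{DM} states that for $\lambda\in\spec\setminus\fD$, a centered typical process with covariance $\im G(\lambda)$ is Gaussian. We remove the assumption on the covariance and enlarge the range of energies.

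\begin{thm}\label{thm:typical}
Let $\lambda\in\spec\setminus\fS$. Every typical process $X$ with finite variance and $AX=\lambda X$ is Gaussian. If $\lambda\notin\fC$, then $X-\bE X$ has the law of $\sigma\Psi^\lambda$ for some $\sigma\ge0$.
\end{thm}

One might hope to exclude only the eigenvalues of $A_\cT$, or to improve the scale in Theorem \ref{thm:main}(3). Neither is possible.

\begin{prop}\label{prop:sharp}
\begin{enumerate}[\rm(1)]
\item For any $\bd$ and any $\lambda$ in the bulk, with probability $1-o(1)$ there is a new unit vector with $\|(A-\lambda)\psi\|\le C/\log N$ whose local limit is identically zero.
\item For $\bd=\left(\begin{smallmatrix}1&2\\2&0\end{smallmatrix}\right)$, the point $0\in\spec$ is not an eigenvalue of $A_\cT$, but there is a bounded, non-Gaussian typical solution of $AX=0$.
\item For $\bd=\left(\begin{smallmatrix}0&d\\d&0\end{smallmatrix}\right)$ with $d\ge3$, the process equal to $\Psi^0$ on one type and to zero on the other is a typical solution of $AX=0$.
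\end{enumerate}
\end{prop}

Part (3) also shows that $\lambda=0$ must be excluded from \cite[Theorem 1.8]{DM} when $d_1=d_2$. We do not classify the typical processes at individual points of $\fS$.

Our proof follows the scheme of \cite{BS}: count labelings by a star--edge entropy (see also \cite{Bowen,BBS}), then add Gaussian noise. The orthogonal basis built from cavity Green's functions comes from \cite{DM}. Noise with covariance proportional to $\im(A-z)^{-1}$ on the finite graph, combined with Ornstein--Uhlenbeck monotonicity, is used for regular graphs in \cite{HHW}. We work at $\eta>0$ and write the entropy deficit as an integral of squares. These squares measure how much better the signal on an edge can be estimated from a noisy star than from the noisy edge. When they vanish, both the law and its covariance are determined. To obtain variance one, we show that a large entry of $\psi$ is detected by a star before it is detected by an edge. In the bulk, this limits each dyadic range of heights to mass about $\eta$, and there are $O(\log N)$ such ranges. The very largest entries are handled by a non-concentration argument in the spirit of Brooks and Lindenstrauss \cite{BL}.

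\section{Preliminaries}
\subsection{Notation and conventions}
Constants $c,C>0$ may change from line to line and may depend on $\bd$ and the energy. We write $d_v$ for the degree of $v$, $d_*$ for the maximum degree, and $C_v$ for the star at $v$. Restriction to a star or an edge $e=vw$ is denoted by a subscript. If $f$ depends only on types, then
\be\label{eq:mtp}
\bE_o\sum_{w\sim o}f(o,w)=\bE_o\sum_{w\sim o}f(w,o).
\ee

A \emph{star law} $U$ is an invariant family of laws on the stars of $\cT$ which agree on common edges. Its \emph{Markov extension} $U^\rM$ is obtained by gluing the stars conditionally independently across edges. On a fixed ball, $U\mapsto U^\rM$ is Lipschitz in total variation, as one sees by coupling one star at a time. The same terms apply to labels on directed edges. We write $\bH$ for entropy, taken with respect to counting measure in discrete coordinates and Lebesgue measure in continuous ones, and set
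\[
\Delta(U)=\bE_o\Big[\bH(U_{C_o})-\frac12\sum_{w\sim o}\bH(U_{ow})\Big].
\]

Fix $z=\lambda+\ri\eta\in\bC^+$. Let $W$ be the centered Gaussian process on $\cT$ with covariance $K=|A-z|^{-2}=\im G/\eta$, and let $W_\cG$ be its analogue on $\cG$. Put
\[
T=\frac{\im m(z)}{\eta},\qquad \tau_{wv}=\frac{\im\zeta_{wv}}{\eta},\qquad L(z)=\bE_o\big(\log|A_\cT-z|\big)_{oo},
\]
so that $W=\sqrt T\,\Psi^z$. For real $\phi$, define
\[
r_v(\phi)=((A-\lambda)\phi)_v,\qquad \cR_v(\phi)=r_v(\phi)^2+\eta^2\phi_v^2,\qquad q_{wv}(\phi)=\frac{|\phi_w+\zeta_{wv}\phi_v|^2}{\tau_{wv}}.
\]
Note that $\sum_v\cR_v(\phi)=\|(A-z)\phi\|^2$. Our main functional is
\[
I(U)=\bE_o\Big[\KL(U_{C_o}\|W_{C_o})-\frac12\sum_{w\sim o}\KL(U_{ow}\|W_{ow})\Big].
\]
We use it only for star laws with finite second moments and finite relative entropies. The next two lemmas are proved in Appendix \ref{sec:green}.

\begin{lemma}\label{lem:precision}
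For every $z\in\bC^+$, the process $W$ is Markov. Its inverse covariances on a star and on an edge $e=vw$ are the quadratic forms
\[
Q_v=\cR_v+\sum_{w\sim v}q_{wv},\qquad Q_e=q_{wv}+q_{vw}.
\]
Moreover,
\be\label{eq:IDelta}
I(U)=-\Delta(U)+\tfrac12\bE_o\cR_o(U)+\tfrac12\log2\pi-L(z).
\ee
\end{lemma}

\begin{lemma}\label{lem:boundary}
Let $\lambda_*\in\spec\setminus\fS$, and let $z\in\bC^+$ be close to $\lambda_*$.
\begin{enumerate}[\rm(1)]
\item We have $T\asymp\tau_{wv}\asymp K_{vv}$ and $T\le C/\eta$, and $T\to\infty$ as $z\to\lambda_*$. If $\re z\in\spec$ then $T\ge c\eta^{-1/2}$, and if $\lambda_*$ is in the bulk then $T\ge c/\eta$. Also
\be\label{eq:coercive}
q_{wv}(\phi)\ge c\eta^2T|\phi_{vw}|^2.
\ee
\item As $z\to\lambda_*$, the forms $Tq_{wv}$ converge to forms $\bar q_{wv}$. The form $\bar a_v=\sum_{w\sim v}\bar q_{wv}$ is positive definite on $H_v=\{\phi\in\bR^{C_v}:\sum_{w\sim v}\phi_w=\lambda_*\phi_v\}$, and $\bar a_e=\bar q_{wv}+\bar q_{vw}$ is positive definite on $\bR^e$. The process $\Psi^{\lambda_*}$ exists, is Markov, and is standard Gaussian in each of these Euclidean spaces. Thus $\bR^e$ is identified with a plane $H_e\subset H_v$, and restriction to $e$ is the orthogonal projection $P_e$.
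\item Let $n_v\in H_v$ be the unit vector representing a positive multiple of $\phi\mapsto\phi_v$. For $e\ni v$, let $f_e$ be a unit vector of $H_e$ orthogonal to $n_v$. If $v$ is branching, the $f_e$ span $n_v^\perp$, and no two of them are parallel or orthogonal.
\item The planes $H_e$ along the path between consecutive $v,v'$ are isometrically identified. For some consecutive pair, $n_v$ and $n_{v'}$ are not parallel.
\end{enumerate}
Furthermore, $\fC$ is finite and has the properties stated in the introduction.
\end{lemma}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:typical}}
We deduce the theorems from four propositions. In Lemma \ref{lem:count} we define sets $\Omega_N$ of graphs with $\bP(\Omega_N)\to1$. Sequences indexed by $N$ may run along subsequences.

\begin{prop}\label{prop:entropy}
Suppose that $\cG_N\in\Omega_N$, $\|x_N\|^2\le CN$, and $\distr(x_N)$ converges to a process $X$ with $AX=\lambda X$. Let $z=\lambda+\ri\eta$ and $U=\sqrt TX+W$, with $W$ independent of $X$. Then, with $c_k>0$ depending only on $k$ and $\bd$,
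\[
I(U)+c_k\,d_{TV}(U_{B_k},U^\rM_{B_k})^2\le\tfrac12\eta^2T\,\bE_oX_o^2.
\]
\end{prop}

For a star law $U$ and $\gamma>0$, let $Y=\sqrt\gamma U+\Psi^z$ with independent noise, and define
\[
\cN_\gamma(U)=\bE_o\sum_{w\sim o}\Big|\bE[U_{ow}\mid Y_{C_o}]-\bE[U_{ow}\mid Y_{ow}]\Big|^2 .
\]

\begin{prop}\label{prop:squares}
For every $z\in\bC^+$,
\be\label{eq:massterm}
I(U)\ge\eta^2\,\bE_o\big[K_{oo}\KL(U_o\|W_o)\big]\ge0.
\ee
For $z$ close to a point of $\spec\setminus\fS$,
\be\label{eq:nonlocal}
I(\sqrt TU)\ge c\eta^2T^2\int_0^\infty\cN_\gamma(U)\rd\gamma.
\ee
\end{prop}

\begin{prop}\label{prop:rigid}
Let $\lambda\in\spec\setminus\fS$, and let $X$ be invariant with finite variance and $AX=\lambda X$. Suppose that $\int_0^\infty\cN_\gamma(X+\Psi^z)\rd\gamma\to0$ for $z=\lambda+\ri\eta$, $\eta\to0$, where the summands are independent. Then $X$ is Gaussian on every star. If $\lambda\notin\fC$, there is $\sigma\ge0$ such that $X$ has the covariance of $\sigma\Psi^\lambda$ on every star.
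\end{prop}

\begin{prop}\label{prop:mass}
Let $\cG_N\in\Omega_N$ and $\lambda_N\in\spec$, with $\lambda_N\to\lambda_*\in\spec\setminus\fS$. Let $\psi_N$ be unit vectors with $\|(A-\lambda_N)\psi_N\|\le\eta_N$, where
\[
\log^{-3}N\le\eta_N\to0,\qquad T(\lambda_N+\ri\eta_N)/\log N\to\infty.
\]
Then
\[
\lim_{M\to\infty}\limsup_{N\to\infty}\sum_{v:\,N\psi_N(v)^2>M}\psi_N(v)^2=0.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:typical}]
A typical $X$ is a limit of $\distr(x_N)$ for some $\cG_N\in\Omega_N$. Since $X$ has finite variance, truncating $x_N$ at a slowly growing level gives $\|x_N\|^2\le CN$ without changing the limit. We use only these properties of $X$.

Propositions \ref{prop:entropy} and \ref{prop:squares} give $\int\cN_\gamma(X+\Psi^z)\rd\gamma\le C/T\to0$. By Proposition \ref{prop:rigid}, $X$ is Gaussian on stars. Hence $(X+\Psi^z)^\rM$ is Gaussian. It converges to $(X+\Psi^\lambda)^\rM$ as $\eta\to0$, because the limiting edge covariances are invertible. Since $I\ge0$ and $\eta^2T\to0$, Proposition \ref{prop:entropy} shows that $X+\Psi^\lambda$ equals its Markov extension, and so is Gaussian. Dividing characteristic functions, $X$ is Gaussian. If $\lambda\notin\fC$, then $X+\Psi^\lambda$ and $\bE X+\sqrt{1+\sigma^2}\,\Psi^\lambda$ are Markov processes with the same star law. This identifies $X$.
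\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If (1) fails for every $\delta$, there are counterexamples with $\cG_N\in\Omega_N$, $\lambda_N\to\lambda\in\cK$ and $\delta_N=\|(A-\lambda_N)\psi_N\|\to0$. By tightness we may assume $\distr(\sqrt N\psi_N)\to X$. Then $AX=\lambda X$ and $\bE_oX_o^2\le1$. Also $\bE X=0$, since $\psi_N$ is new and second moments are bounded. By the preceding proof, $X=\sigma\Psi^\lambda$ in law, with $\sigma\le1$. As $\Psi^{\lambda_N}\to\Psi^\lambda$, this is a contradiction.

For (2) and (3) we argue in the same way, with $\delta_N=o(\log^{-2}N)$ and $\delta_N=o(\log^{-1}N)$ respectively. By Lemma \ref{lem:boundary}(1), Proposition \ref{prop:mass} applies with $\eta_N=\max(\delta_N,\log^{-3}N)$. The squared entries of $\sqrt N\psi_N$ are therefore uniformly integrable. So $\sigma=1$, and the convergence holds in the $2$-Wasserstein distance.
\end{proof}

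\section{Entropy inequalities for typical processes}
A \emph{labeling} $\ell$ assigns an integer $\ell_{wv}\in[-N,N]$ to each directed edge of $\cG$. The \emph{profile} of $v$ consists of its type and the list $\ell_v=(\ell_{vw},\ell_{wv})_{w\sim v}$. The \emph{empirical law} $\mu$ of $\ell$ is the star law of $\distr(\ell)$, and $|\mu|$ is the number of profiles in its support. There are at most $N^{Cj}$ empirical laws with $|\mu|\le j$.

\begin{lemma}\label{lem:count}
There are sets $\Omega_N$ with $\bP(\Omega_N)\to1$ such that every $\cG\in\Omega_N$ has the following properties.
\begin{enumerate}[\rm(G1)]
\item For every $\mu$, at most $\exp(N\Delta(\mu)+C|\mu|\log N)$ labelings have empirical law $\mu$.
\item Let $\cA$ be a finite set of label patterns on $B_k$, and let $\epsilon>0$ be rational. Suppose $N\ge N_0(k,\cA,\epsilon)$ and $|\mu|\le N/\log^2N$. If we count only labelings with $|\distr(\ell)(\cA)-\mu^\rM(\cA)|>\epsilon$, the bound in {\rm(G1)} improves by a factor $e^{-c_k\epsilon^2N}$.
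\item For every $j$, there are at most $C^j\log N$ cycles of length $j$.
\item Every set $S$ of at most $N^{2/3}$ vertices spans at most $|S|(1+C/\log N)$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
We may work with uniform matchings of half-edges, one for each pair of types. They produce a simple graph with probability bounded below, and that graph is then uniform (see \cite{Wormald}).

Fix $\mu$. Under the product of the star laws $\mu_i$, every assignment of profiles with empirical law $\mu$ has probability $\exp(-\sum_i|V_i|\bH(\mu_i))$. So there are at most $\exp(\sum_i|V_i|\bH(\mu_i))$ such assignments. Fix one. Suppose there are $n$ half-edges from type $i$ to type $j$, of which $n_a$ carry the pair of labels $a$. The matching must send $a$ to the reversed pair. For $i\ne j$ this has probability
\[
\frac{\prod_an_a!}{n!}\le N^{C|\mu|}e^{-n\bH(\mu_{ij})},
\]
where $\mu_{ij}$ is the edge marginal. For $i=j$ we get the square root of this bound, using $(n-1)!!=n^{O(1)}\sqrt{n!}$. Thus the expected number of labelings is at most $\exp(N\Delta(\mu)+C|\mu|\log N)$. Markov's inequality and a union bound over $\mu$ give (G1), with a larger $C$.

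Conditionally on being compatible with the profiles, the matching is uniform within each class $a$, independently across classes. Explore a ball from a random root. This differs from sampling $\mu^\rM$ only in that half-edges are drawn without replacement. A class is visited with probability $O_k(n_a/N)$, and a repetition within it has probability $O_k(1/n_a)$. So $\distr(\ell)(\cA)$ has mean $\mu^\rM(\cA)+O_k(|\mu|/N)$. A switching changes it by $O_k(1/N)$. By Azuma's inequality, as in \cite[Theorem 2.19]{Wormald}, a deviation of $\epsilon$ has probability at most $2e^{-c_k\epsilon^2N}$. This gives (G2) for each triple $(k,\cA,\epsilon)$ with probability $1-o(1)$. There are countably many triples, so we can choose $N_0$ by diagonalization.

Any $j$ given pairs of half-edges are matched with probability at most $(C/N)^j$. The expected number of $j$-cycles is thus at most $C^j$, which gives (G3). The expected number of $s$-sets spanning at least $s+j$ edges, where $j\le d_*s$, is at most
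\[
\binom Ns\binom{(d_*s)^2}{s+j}(C/N)^{s+j}\le C^s(s/N)^j.
\]
Take $s\le N^{2/3}$ and $j=\lfloor C's/\log N\rfloor+1$. The bound is at most $N^{-1/6}(Ce^{-C'/6})^s$, and summing over $s$ gives (G4) for large $C'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:entropy}]
Fix $z$ and $\rho>0$. Let $\phi=\sqrt Tx_N+|A-z|^{-1}g$, where $g$ is a standard Gaussian vector. By (G3), almost all balls of fixed radius are trees. Approximating $|A-z|^{-1}$ by polynomials in $A$ and using the law of large numbers, $\distr(\phi)$ converges in probability to the law of $U$. Similarly, $\log|\det(A-z)|=NL(z)+o(N)$.

There is therefore a set of vectors $\phi$, of probability at least $1/2$, on which $\distr(\phi)\to U$ uniformly, $\|\phi\|^2\le CN$, and $\|g\|^2\ge N-N^{2/3}$. On this set the density of $\phi$ is at most $e^{-Nh_0+o(N)}$, where $h_0=\frac12\log(2\pi e)-L(z)$. So the set produces at least $\exp(N(h_0-\log\rho)-o(N))$ different labelings $\ell_{wv}=\lfloor\phi_w/\rho\rfloor$.

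By Chebyshev's inequality, their empirical laws satisfy $|\mu|=O(N^{1-c})$, so only $e^{o(N)}$ laws occur. These laws converge to that of $U^\rho=\lfloor U/\rho\rfloor$ with bounded second moments. Hence $\Delta(\mu)\to\Delta(U^\rho)$ and $\mu^\rM\to(U^\rho)^\rM$. Applying (G1) and (G2), and optimizing over $\cA$ and $\epsilon$, we get
\[
\Delta(U^\rho)+\log\rho\ge h_0+c_k\,d_{TV}\big(U^\rho_{B_k},(U^\rho)^\rM_{B_k}\big)^2.
\]
The marginals of $U$ have bounded continuous densities and finite second moments. As $\rho\to0$, their piecewise constant approximations converge in $L^1$ and in entropy. A star has dimension $d_o+1$ and an edge has dimension $2$, so the left side tends to $\Delta(U)$. Finally, $\bE_o\cR_o(U)=1+\eta^2T\,\bE_oX_o^2$, and \eqref{eq:IDelta} gives the result.
\end{proof}

\section{Entropy relative to the Gaussian wave}
\begin{proof}[Proof of Proposition \ref{prop:squares}]
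Let $Y=\sqrt\gamma U+W$, with $W$ independent of $U$. For a vertex, edge or star $\Gamma$, put
\[
S^\Gamma=\bE\Big[U_\Gamma-\frac{\sqrt\gamma}{1+\gamma}Y_\Gamma\,\Big|\,Y_\Gamma\Big].
\]
Let $Q_\Gamma$ be the inverse covariance of $W_\Gamma$. The integrated de Bruijn identity \cite{Barron}, in the estimation form of \cite{Verdu}, states that when $U_\Gamma$ has finite second moments,
\be\label{eq:debruijn}
\KL(U_\Gamma\|W_\Gamma)=\frac12\int_0^\infty\bE\,Q_\Gamma(S^\Gamma)\rd\gamma.
\ee
For an edge $e=ow$, we have $S^e=\bE[S^{C_o}_e\mid Y_e]$. Thus
\[
\bE q_{wo}(S^{C_o})-\bE q_{wo}(S^e)=\bE q_{wo}(S_e^{C_o}-S^e).
\]
By Lemma \ref{lem:precision} and \eqref{eq:mtp}, we obtain
\[
I(U)=\frac12\int_0^\infty\bE_o\Big[\cR_o(S^{C_o})+\sum_{w\sim o}q_{wo}\big(\bE[U_{ow}\mid Y_{C_o}]-\bE[U_{ow}\mid Y_{ow}]\big)\Big]\rd\gamma.
\]
Both terms are nonnegative. By Jensen's inequality, $\bE\cR_o(S^{C_o})\ge\eta^2\bE(S^{\{o\}})^2$, so \eqref{eq:debruijn} for a single vertex gives \eqref{eq:massterm}. Keeping the second term, replacing $U$ by $\sqrt TU$, and using \eqref{eq:coercive} gives \eqref{eq:nonlocal}.
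\end{proof}

The factor $T^2$ in \eqref{eq:nonlocal} exceeds the factor $T$ in Proposition \ref{prop:entropy}. This is why we need only $T\to\infty$, and not $\im m(\lambda)>0$.

\section{Rigidity in the entropy inequality}
In this section we prove Proposition \ref{prop:rigid}.

\subsubsection*{Passing to the real axis}
Choose $z_n\to\lambda$ and $\gamma_n\to\gamma\in[1,2]$ with $\cN_{\gamma_n}(X+\Psi^{z_n})\to0$. The observation in the definition of $\cN$, divided by $\sqrt{\gamma_n}$, is $X$ plus an independent copy of $s_n\Psi^{z_n}$, where $s_n^2=1+1/\gamma_n$. Call it $Y^n$. On a star or an edge, the posterior mean of $X+\Psi^{z_n}$ is $(\bE[X\mid Y^n]+\gamma_nY^n)/(1+\gamma_n)$. Therefore, for $v\in e$,
\[
\bE\big|X_e-\bE[X_e\mid Y^n_e]\big|^2-\bE\big|X_e-\bE[X_e\mid Y^n_{C_v}]\big|^2\to0.
\]
Let $Y=X+s\Psi^\lambda$, where $s=\lim s_n$. The first term converges to its value for $Y$. This follows from Bayes' formula and dominated convergence, since the limiting noise on $e$ is nondegenerate. The limit superior of the second term is at most its value for $Y$, as we see by testing with bounded continuous estimators. Hence
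\be\label{eq:local}
\bE[X_e\mid Y_{C_v}]=\bE[X_e\mid Y_e].
\ee

\subsubsection*{The Hessian at a branching vertex}
The variables $Y_{C_v}$ and $Y_e$ have smooth positive densities $p_v$ and $p_e$ on the Euclidean spaces $H_v$ and $H_e$. On either space, the posterior mean of $X$ at $y$ is $y+s^2\nabla\log p(y)$. So \eqref{eq:local} says $P_e\nabla\log p_v(y)=\nabla\log p_e(P_ey)$. Let $M_v$ and $M_e$ be the Hessians of $\log p_v$ and $\log p_e$. Differentiating, $M_v(y)$ preserves each plane $H_e$ and acts on it as $M_e(P_ey)$.

Let $v$ be branching. By Lemma \ref{lem:boundary}(3), two of these planes intersect in $\bR n_v$. Thus $n_v$ is an eigenvector of $M_v(y)$, with eigenvalue $\mathsf a_v(y)$, say. Each $f_e$ is then also an eigenvector. No two of the $f_e$ are orthogonal, so they share an eigenvalue $\mathsf b_v(y)$. Both eigenvalues depend only on $P_ey$, for every $e$, and hence only on $\langle y,n_v\rangle$. Moreover,
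\[
\partial_{n_v}\mathsf b_v=\partial_{n_v}\partial_{f_e}^2\log p_v=\partial_{f_e}\langle M_vn_v,f_e\rangle=0.
\]
So $\mathsf b_v$ is constant.

\subsubsection*{Comparing consecutive vertices}
Let $v,v'$ be consecutive. The edges between them carry the same plane and the same Hessian. This Hessian has eigenvalues $\mathsf a_v,\mathsf b_v$ in the directions $n_v,n_v^\perp$, and likewise for $v'$. There are three cases.
\begin{itemize}
\item If $n_v$ and $n_{v'}$ are parallel, then $(\mathsf a_v,\mathsf b_v)=(\mathsf a_{v'},\mathsf b_{v'})$.
\item If they are orthogonal, then $(\mathsf a_v,\mathsf b_v)=(\mathsf b_{v'},\mathsf a_{v'})$.
\item Otherwise the Hessian is scalar, and all four eigenvalues agree.
\end{itemize}
In the last two cases $\mathsf a_v$ and $\mathsf a_{v'}$ are constant, and the first case propagates constancy. By Lemma \ref{lem:boundary}(4) and connectivity, every $\mathsf a_v$ is constant. So all the Hessians are constant, including those at vertices of degree $2$. Thus $Y$, and hence $X$, is Gaussian on stars.

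Suppose $\mathsf a_v\ne\mathsf b_v$ for one $v$. Then this holds for all branching vertices, and the third case never occurs. The sign of $\mathsf a_v-\mathsf b_v$ depends only on the type of $v$, and it shows that $\lambda$ is split. If $\lambda\notin\fC$, all the Hessians are therefore the same multiple of the identity. On stars, the covariance of $Y$, and hence that of $X$, is then a fixed multiple of the covariance of $\Psi^\lambda$. \qed

\section{No loss of mass}
We now prove Proposition \ref{prop:mass}. Let $\cG\in\Omega_N$. The symbol $\cE$ denotes a quantity of the form $(\log N)^C$, with $C$ changing from line to line.

\subsection{An entropy inequality with polylogarithmic error}
The error $o(N)$ in the proof of Proposition \ref{prop:entropy} is too large to see small sets. We reduce it by summing Gaussian densities over a fine lattice, which is almost exact.

Fix a large constant $R$. For now, let $z=\lambda+\ri\eta$ be any point with $|\lambda|\le2R$ and $\frac12\log^{-3}N\le\eta\le2R$. Labels will lie in $\rho\mathbb Z$, with $\rho=1/\log N$, and we apply (G1) to $\ell/\rho$. Let $g_s$ be the centered Gaussian density of variance $s^2$. Put $s^2=1/(2d_*)$ and $s_v^2=1-d_vs^2$, and define
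\[
\Theta_v(y,\ell_v)=e^{-\eta^2y^2/2}\,g_{s_v}\Big(\sum_{w\sim v}\ell_{wv}-\lambda y\Big)\prod_{w\sim v}\rho\, g_s(\ell_{vw}-y),\qquad \bar\Theta_v(\ell_v)=\int_\bR\Theta_v(y,\ell_v)\rd y.
\]
In $\prod_v\Theta_v(\phi_v,\ell_v)$, we may move each factor $\rho g_s(\ell_{wv}-\phi_w)$ from $w$ to $v$. The factor at $v$ becomes
\be\label{eq:regroup}
\begin{split}
&e^{-\eta^2\phi_v^2/2}g_{s_v}\Big(\sum_w\ell_{wv}-\lambda\phi_v\Big)\prod_w\rho\, g_s(\ell_{wv}-\phi_w)\\
&\qquad=\frac{1+O(N^{-2})}{\sqrt{2\pi}}\,e^{-\cR_v(\phi)/2}\,\kappa_v\big((\ell_{wv})_w\mid\phi_{C_v}\big).
\end{split}
\ee
Here $\kappa_v$ is the Gaussian probability distribution on $(\rho\mathbb Z)^{d_v}$ with center $(\phi_w-s^2r_v(\phi))_w$ and covariance parameter $s^2\mathrm{Id}-s^4\mathbf 1\mathbf 1^\top$. To obtain \eqref{eq:regroup}, complete the square and use Poisson summation. The relative error is $O(e^{-c/\rho^2})$, uniformly in the center. The same estimate shows that $\kappa_v$ has sub-Gaussian tails.

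Given an empirical law $\mu$, sample labels $\ell$ on $\cT$ from $\mu^\rM$. Given $\ell$, let the variables $U_v$ be independent with densities $\Theta_v(\cdot,\ell_v)/\bar\Theta_v(\ell_v)$. We denote the resulting star law by $U(\mu)$, and set
\[
J(\mu)=-\Delta(\mu)-\bE_o\log\bar\Theta_o(\ell_o)-L(z).
\]

\begin{lemma}\label{lem:glue}
We have $I(U(\mu))\le J(\mu)+O(N^{-2})$.
\end{lemma}

\begin{proof}
Write $U=U(\mu)$, and let $\ell_e$ be the pair of labels on an edge $e$. All entropies below are finite, as $\mu$ has finite support. Given $\ell_o$, the coordinates of $U_{C_o}$ are independent, and the law of $U_w$ depends only on $\ell_e$ for $e=ow$. Given $\ell_e$, the variables $U_o$ and $U_w$ are independent. Expanding the star--edge entropy of $(\ell,U)$ in both orders and using \eqref{eq:mtp},
\[
\Delta(\mu)+\bE_o\bH(U_o\mid\ell_o)=\Delta(U)+\bE_o\Big[\bH(\ell_o\mid U_{C_o})-\frac12\sum_{e\ni o}\bH(\ell_e\mid U_e)\Big].
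\]
Conditioning reduces entropy, so
\begin{align*}
\bH(\ell_o\mid U_{C_o})&\le\bH\big((\ell_{wo})_w\mid U_{C_o}\big)+\sum_{w\sim o}\bH(\ell_{ow}\mid\ell_{wo},U_{ow}),\\
\bH(\ell_e\mid U_e)&\ge\bH(\ell_{ow}\mid\ell_{wo},U_e)+\bH(\ell_{wo}\mid\ell_{ow},U_e).
\end{align*}
By \eqref{eq:mtp}, the bracket therefore averages to at most $\bE_o\bH((\ell_{wo})_w\mid U_{C_o})$. By Gibbs' inequality, this is at most $-\bE_o\log\kappa_o$. On the other hand, \eqref{eq:mtp} and \eqref{eq:regroup} give
\begin{align*}
\bE_o\log\bar\Theta_o-\bE_o\bH(U_o\mid\ell_o)&=\bE_o\log\Theta_o(U_o,\ell_o)\\
&=-\tfrac12\log2\pi-\tfrac12\bE_o\cR_o(U)+\bE_o\log\kappa_o+O(N^{-2}).
\end{align*}
Adding these relations and using \eqref{eq:IDelta} proves the lemma.
\end{proof}

For a vector $x$ on $\cG$, let $\bP_x$ be the law of the pair $(\phi,\ell)$, where $\phi=x+W_\cG$ and the labels are drawn from $\prod_v\kappa_v(\cdot\mid\phi)$. Call a sample \emph{tame} if $|((A-z)W_\cG)_v|\le C\sqrt{\log N}$ for all $v$, and every label is within $C\sqrt{\log N}$ of its center. Since $\bE|((A-z)W_\cG)_v|^2=1$, a sample is tame with probability $1-o(1)$.

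\begin{lemma}\label{lem:fine}
Suppose $|\lambda|\le R$, $\log^{-3}N\le\eta\le1$ and $\|x\|\le N^{2/3}$. Every set $\cB$ of tame samples with $\bP_x(\cB)\ge1/4$ contains a sample whose empirical law $\mu$ satisfies
\[
N\,I(U(\mu))\le C\|(A-z)x\|^2+\cE.
\]
\end{lemma}

\begin{proof}
In a tame sample, $|W_\cG(v)|\le C\sqrt{\log N}/\eta$ for all $v$. All but $C\eta^2\|x\|^2/\log^2N$ vertices therefore have all their labels bounded by $C\log N/\eta$. Hence $|\mu|\log N\le\cE+C\eta^2\|x\|^2$. Also, $\ell/\rho$ takes values in $[-N,N]$.

Let $u(z)=\log|\det(A-z)|-NL(z)$. By \eqref{eq:regroup},
\[
\bP_0(\ell)=(1+o(1))\,|\det(A-z)|\prod_v\bar\Theta_v(\ell_v).
\]
Using (G1), summing over $\mu$, and applying Lemma \ref{lem:glue},
\be\label{eq:P0}
\log\bP_0(\cB)\le u(z)-N\min_{\cB}I(U(\mu))+C\eta^2\|x\|^2+\cE.
\ee
Take $x=0$ and let $\cB$ be the set of all tame samples. Since $I\ge0$, we get $u\ge-\cE$ throughout the rectangle of values of $z$ fixed at the start of this subsection.

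We turn this into an upper bound. By (G3), $\operatorname{tr}A^j$ differs from $N\bE_o(A_\cT^j)_{oo}$ by at most $C^j\log N$, because a closed walk whose lift is not closed contains a cycle of length at most $j$. Expanding the logarithm, $|u(\ri R)|\le C\log N$ when $R$ is large. The function $u+\cE$ is nonnegative and harmonic in the rectangle. Harnack's inequality, along a chain of $O(\log\log N)$ discs from $\ri R$, gives $u(z)\le\cE$ for $z$ as in the lemma.

Finally, $\KL(\bP_x\|\bP_0)=\frac12\|(A-z)x\|^2$. The data processing inequality gives
\[
\log\bP_0(\cB)\ge-2\|(A-z)x\|^2-4\log2.
\]
We combine this with \eqref{eq:P0} and $\eta^2\|x\|^2\le\|(A-z)x\|^2$.
\end{proof}

From now on, $z=\lambda_N+\ri\eta_N$ and $\xi=\sqrt N\psi_N$. Thus $T/\log N\to\infty$ and $\eta\le C/T$.

\begin{lemma}\label{lem:coupling}
There is $C_1$ such that for every $1\le t\le\log N-C_1\log\log N$ there is a star law $U$ with
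\be\label{eq:smallN}
\int_0^\infty\cN_\gamma(U)\rd\gamma\le Ce^{-t}/T.
\ee
It can be coupled with a uniform vertex $v$ of $\cG$ so that $U_{C_o}=e^{-t/2}\xi_{C_v}+\omega$, where
\be\label{eq:omega}
\bP(|\omega|>h)\le Ce^{-ch^2}+\frac{Ce^{-t}}{tT}\qquad\text{for all }h\ge0.
\ee
\end{lemma}

\begin{proof}
Consider a tame sample from $\bP_x$, and put $b_v=|((A-z)x)_v|$. We have $|\ell_{vw}-\phi_v|\le C\sqrt{\log N}+b_w$. The function $-\log\Theta_v(\cdot,\ell_v)$ is quadratic with second derivative at least $1$. Its derivative at $\phi_v$ is $O(\sqrt{\log N}+\sum_{w\in C_v}b_w)$, so the same bound holds for the distance from its minimizer to $\phi_v$.

Realize $\ell_o$ as the profile of a uniform vertex $v$, with randomly ordered neighbors. Since $T/\log N\to\infty$, both $|U(\mu)_o-\ell_{ow}|$ and $|\ell_{ow}-\phi_v|$ are $O(\sqrt T)$, except with probability $C\sum_vb_v^2/(NT)+C/N$. By invariance the same holds with the two ends of the edge exchanged. Thus
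\be\label{eq:close}
\bP\big(|U(\mu)_{C_o}-\phi_{C_v}|>C\sqrt T\big)\le\frac{C\|(A-z)x\|^2}{NT}+\frac CN.
\ee

First take $x=0$. By Lemma \ref{lem:fine} and \eqref{eq:massterm}, with probability at least $3/4-o(1)$ the sample is tame and $\KL(U(\mu)_o\|W_o)\le\cE/N$ for every type of $o$. For probability measures $\nu,\nu'$ and an event $F$, we have $\nu(F)\le\KL(\nu\|\nu')+2\nu'(F)$. With \eqref{eq:close}, it follows that with probability at least $3/4-o(1)$,
\be\label{eq:noisetail}
\frac1N\#\{v:|W_\cG(v)|>h\sqrt T\}\le Ce^{-ch^2}+\frac\cE N\qquad\text{for all }h\ge0.
\ee
Now take $x=\sqrt Te^{-t/2}\xi$, so that $\|(A-z)x\|^2\le2\eta^2Te^{-t}N$. Apply Lemma \ref{lem:fine} to the tame samples satisfying \eqref{eq:noisetail}, and let $U=U(\mu)/\sqrt T$. For large $C_1$, every error $\cE/N$ is at most $e^{-t}/(tT)$. Also $\eta^2\le C/(tT)$. So \eqref{eq:smallN} follows from \eqref{eq:nonlocal}, and \eqref{eq:omega} follows from \eqref{eq:close} and \eqref{eq:noisetail}.
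\end{proof}

\subsection{Reduction to jumps}
Let $\bar a_v,\bar a_e$ be the forms of Lemma \ref{lem:boundary} at $\lambda_*$, and take $r_v$ at $\lambda_N$. Given $c_0\in(0,1)$, call a pair $(v,e)$ with $v\in e$ a \emph{jump} if
\[
\xi_e\ne0,\qquad|r_v(\xi)|\le|\xi_e|,\qquad\bar a_v(\xi)\ge(1+c_0)\,\bar a_e(\xi).
\]

\begin{lemma}\label{lem:jump}
There are $c_0$ and $k_0$ such that the following holds for large $N$ and every edge $e_0$ of $\cG$. Within distance $k_0$ of $e_0$, there is either a vertex with $r_v(\xi)^2\ge c_0|\xi_{e_0}|^2$ or a jump with $|\xi_e|^2\ge c_0|\xi_{e_0}|^2$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:boundary}(4), we can choose $k_0$ so that the $(k_0-1)$-neighborhood of every edge of $\cT$ contains a consecutive pair with nonparallel $n_v,n_{v'}$. Take counterexamples with $c_0\to0$ and $N\to\infty$. Lift them to $\cT$, normalize so that $|\xi_{e_0}|=1$, and pass to subsequences freely. The residuals in the neighborhood tend to zero.

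Suppose that $\xi_e$ has a nonzero limit and $v\in e$ is in this neighborhood. Eventually $(v,e)$ is not a jump, so $\bar a_v(\xi)\le(1+o(1))\bar a_e(\xi)$. Since $\bar a_v+r_v^2$ is uniformly positive definite, $\xi_{C_v}$ has a limit $y\in H_v$. It satisfies $\bar a_v(y)\le\bar a_e(y)$, which means $y\in H_e$. For any other edge $e'\ni v$ we have $P_{e'}y\ne0$. This is clear if $d_v=2$. If $v$ is branching, $P_{e'}y=0$ would force $y$ to be a multiple of $f_e$ orthogonal to $f_{e'}$, contrary to Lemma \ref{lem:boundary}(3).

By induction, the limit is nonzero on every edge of the neighborhood, and at each vertex it lies in all the planes $H_e$. At a branching vertex it is therefore a nonzero multiple of $n_v$. This is impossible for a nonparallel consecutive pair.
\end{proof}

Since $\sum_vr_v(\xi)^2=o(N)$, it now suffices to prove
\be\label{eq:goal}
\lim_{M\to\infty}\limsup_{N\to\infty}\frac1N\sum_{\text{jumps}:\ |\xi_e|^2>M}|\xi_e|^2=0.
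\ee
At a jump, $|\xi_{C_v}|^2\le C\bar a_v(\xi)$. So for any spectral parameter close to $\lambda_*$, jumps satisfy
\be\label{eq:jumpz}
T\sum_{w\sim v}q_{wv}(\xi)\ge(1+c_0/2)\,TQ_e(\xi).
\ee

\subsection{Intermediate heights}
Put $a_v=T\sum_wq_{wv}$ and $a_e=TQ_e$. Then $a_v(y)\le C|y|^2$, $a_v\le TQ_v$, and $a_e(y)\asymp|y_e|^2$. Let $\beta=c_0/20$. Choose $\epsilon$ small in terms of $\beta$, and then $\gamma_0$ small in terms of $\epsilon$. Let $t$ be at least a large constant, take $U$ from Lemma \ref{lem:coupling}, and let $\gamma\in[\gamma_0,2\gamma_0]$. On the star $C_o$, write $V=\sqrt\gamma U$, $\Psi=\Psi^z$ and $Y=V+\Psi$. By \eqref{eq:omega} and Chebyshev's inequality,
\be\label{eq:core}
\bP(|V|>\epsilon\sqrt t)\le Ce^{-t},\qquad\bP(|V|\le C)\ge\tfrac12 .
\ee
For $e\ni o$, consider the event
\[
F_e=\big\{a_o(Y)\ge2(1+\beta)t,\quad t\le a_e(Y)\le2(1-\beta)t\big\}.
\]
We show that on $F_e$ the star attributes the observation to the signal, while the edge attributes it to the noise.

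\emph{The star.} Suppose $F_e$ occurs and $|V|\le\epsilon\sqrt t$. Then $TQ_o(\Psi)\ge a_o(\Psi)\ge(2+\beta)t$, and $TQ_o(\Psi)$ is a $\chi^2$ variable with $d_o+1$ degrees of freedom. When $|V|>\epsilon\sqrt t$, we use instead \eqref{eq:core} and independence. Together these give
\[
\bE\big[|\Psi|;\,F_e,\,|\Psi|>\epsilon\sqrt t\big]\le Ce^{-(1+c)t}.
\]
Therefore
\be\label{eq:stardetects}
\bE\big[\,|\bE[\Psi_e\mid Y]|;F_e\big]\le\epsilon\sqrt t\,\bP(F_e)+Ce^{-(1+c)t}.
\ee

\emph{The edge.} Let $y\in\bR^e$ with $a_e(y)\le2(1-\beta)t$. By \eqref{eq:core},
\[
\bE\,e^{-a_e(y-V_e)/2}\ge ce^{-(1-\beta)t-C\sqrt t},\qquad\bE\big[|V_e|e^{-a_e(y-V_e)/2};|V|>\epsilon\sqrt t\big]\le C\sqrt t\,e^{-t}.
\]
By Bayes' formula, $|\bE[V_e\mid Y_e=y]|\le2\epsilon\sqrt t$. Hence $|\bE[\Psi_e\mid Y_e]|\ge c'\sqrt t$ on $F_e$, with $c'$ independent of $\epsilon$.

Let $\Upsilon_e=\bE[\Psi_e\mid Y]-\bE[\Psi_e\mid Y_e]$. By \eqref{eq:stardetects}, $\bE[|\Upsilon_e|;F_e]\ge\frac{c'}2\sqrt t\,\bP(F_e)-Ce^{-(1+c)t}$. Young's inequality gives $t\,\bP(F_e)\le C\bE|\Upsilon_e|^2+Ce^{-(1+c)t}$, after decreasing $c$. Since $\Psi=Y-\sqrt\gamma U$, we conclude that
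\be\label{eq:Fbound}
t\,\bE_o\sum_{e\ni o}\bP(F_e)\le C\cN_\gamma(U)+Ce^{-(1+c)t}.
\ee

Let $\cJ(\theta)$ be the set of pairs $(v,e)$ in $\cG$ with
\[
a_v(\xi)\ge(1+2\beta)\theta,\qquad\tfrac23\theta\le a_e(\xi)\le(1-2\beta)\theta.
\]
Take $\theta=2te^t/\gamma$. In the coupling of Lemma \ref{lem:coupling}, $F_e$ occurs whenever $(v,e)\in\cJ(\theta)$ and both $\sqrt\gamma|\omega|$ and $|\Psi|$ are at most $\epsilon\sqrt t$. By \eqref{eq:omega} and the independence of $\Psi$,
\[
\bE_o\sum_{e\ni o}\bP(F_e)\ge\frac{|\cJ(\theta)|}{2N}-Ce^{-2t}-\frac{Ce^{-t}}{tT}.
\]
Insert this in \eqref{eq:Fbound}, integrate over $\gamma\in[\gamma_0,2\gamma_0]$, and use \eqref{eq:smallN}. With $\theta_t=te^t/\gamma_0$, we get
\be\label{eq:dyadic}
\frac1N\int_{\theta_t}^{2\theta_t}|\cJ(\theta)|\rd\theta\le C\Big(\frac1T+e^{-ct}\Big).
\ee
By \eqref{eq:jumpz}, a jump belongs to $\cJ(\theta)$ for all $\theta$ in an interval of length at least $c|\xi_e|^2$, on which $\theta\asymp|\xi_e|^2$. Summing \eqref{eq:dyadic} over $O(\log N)$ dyadic intervals, we obtain for large $M$ and a constant $C_2$,
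\be\label{eq:middle}
\frac1N\sum_{\text{jumps}:\ M<|\xi_e|^2\le N/\log^{C_2}N}|\xi_e|^2\le C\Big(\frac{\log N}{T}+M^{-c}\Big).
\ee

\subsection{The largest entries}
For the remaining jumps we change the spectral parameter. In this subsection $T$, $Q$, $q$ and $\cR$ are taken at $z=\lambda_N+\ri\eta$ with $\eta=\log^{-1/4}N$. Define the numbers $b_v=TQ_v(\xi)$ and $b_e=TQ_e(\xi)$. For $v\in e$ we have $b_e\le b_v$, since $Q_e$ is the inverse covariance of a marginal. Also
\[
\sum_vT\cR_v(\xi)\le2\eta^2TN,\qquad\sum_vb_v\le CN.
\]
With $\chi_\theta(b)=(1-\theta/b)_+$, Lemma \ref{lem:precision} gives
\begin{align*}
\Phi(\theta)&:=\sum_v(b_v-\theta)_+-\sum_e(b_e-\theta)_+\\
&\phantom{:}=\sum_vT\cR_v(\xi)\chi_\theta(b_v)+\sum_v\sum_{w\sim v}Tq_{wv}(\xi)\big[\chi_\theta(b_v)-\chi_\theta(b_{vw})\big].
\end{align*}
All terms in the second line are nonnegative. The integral of the double sum against $\mathrm d\theta/\theta$ on $(0,\infty)$ is
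\[
\sum_v\sum_{w\sim v}Tq_{wv}(\xi)\log\frac{b_v}{b_{vw}}\le\sum_v\sum_{w\sim v}b_{vw}\log\frac{b_v}{b_{vw}}\le CN.
\]
So there is $\theta_0\in[N^{1/2},N^{3/4}]$ with $\Phi(\theta_0)\le CN(\eta^2T+1/\log N)$.

For $\theta\ge\theta_0$, the set $S_\theta=\{v:b_v>\theta\}$ has at most $CN^{1/2}$ elements, and it contains both ends of every edge with $b_e>\theta$. By (G4),
\[
\Phi'(\theta)=\#\{e:b_e>\theta\}-|S_\theta|\le C|S_\theta|/\log N.
\]
Since $\int_0^\infty|S_\theta|\rd\theta\le CN$, we have $\Phi(\theta)\le CN(\eta^2T+1/\log N)$ for all $\theta\ge\theta_0$.

By \eqref{eq:jumpz} and \eqref{eq:coercive}, a jump contributes at least $c\eta^2T^2|\xi_e|^2$ to $\Phi(\theta)$ for all $\theta\in[b_e,(1+c_0/4)b_e]$. Integrate against $\mathrm d\theta/\theta$ over $[cN/\log^{C_2}N,CN]$. Since $T\ge c\eta^{-1/2}$,
\[
\frac1N\sum_{\text{jumps}:\ |\xi_e|^2>N/\log^{C_2}N}|\xi_e|^2\le C\log\log N\Big(\frac1T+\frac1{\eta^2T^2\log N}\Big)\to0.
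\]
Together with \eqref{eq:middle}, this proves \eqref{eq:goal} and Proposition \ref{prop:mass}. \qed

\appendix
\section{Properties of the Green's function}\label{sec:green}
We use the standard consequences of the Schur complement formula,
\be\label{eq:schur}
\zeta_{wv}^{-1}=-z-\sum_{u\sim w,\,u\ne v}\zeta_{uw},\qquad G_{vv}^{-1}=-z-\sum_{w\sim v}\zeta_{wv}=\frac{1-\zeta_{wv}\zeta_{vw}}{\zeta_{vw}}.
\ee
The Ward identity gives $\|G^{(v)}\delta_w\|^2=\tau_{wv}$.

\begin{proof}[Proof of Lemma \ref{lem:precision}]
For $w\sim v$ we have $G(\delta_w+\zeta_{wv}\delta_v)=G^{(v)}\delta_w$, which is supported on the side of the edge containing $w$. Also $G(A-z)\delta_v=\delta_v$. Let $S$ be a finite connected set and $\Gamma=\bigcup_{v\in S}C_v$. Since $K=G^*G$, the vectors
\[
(A-z)\delta_v\quad(v\in S),\qquad\frac{\delta_w+\zeta_{wv}\delta_v}{\sqrt{\tau_{wv}}}\quad(v\in S,\ w\notin S,\ w\sim v)
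\]
form a basis of $\bC^\Gamma$ which is orthonormal for the Hermitian form $K$. So the inverse covariance on $\Gamma$ is the sum of the corresponding forms $\cR_v$ and $q_{wv}$. The same argument applies to the two vectors attached to an edge. This gives $Q_v$ and $Q_e$, and shows that $Q_\Gamma=\sum_{v\in S}Q_v-\sum_{e\subset S}Q_e$, which is the Markov property.

Taking determinants of these bases,
\be\label{eq:dets}
\det Q_v=\frac{|G_{vv}|^{-2}}{\prod_{w\sim v}\tau_{wv}},\qquad\det Q_{vw}=\frac{|1-\zeta_{wv}\zeta_{vw}|^2}{\tau_{wv}\tau_{vw}}.
\ee
Expand the relative entropies in $I(U)$ and use \eqref{eq:mtp}. Then \eqref{eq:IDelta} reduces to
\[
L(z)=\bE_o\Big[-\log|G_{oo}|-\frac12\sum_{w\sim o}\log|1-\zeta_{wo}\zeta_{ow}|\Big],
\]
a formula of \cite{BBGSS}. To check it, remove the absolute values, write $G_{oo}^{-1}=-z-\sum_w\zeta_{wo}$, and differentiate in $z$. By \eqref{eq:mtp} and \eqref{eq:schur}, the terms containing $\zeta_{wo}'$ cancel, leaving $-m(z)$. The two sides thus differ by a constant, and both are $\log|z|+o(1)$ as $z\to\ri\infty$.
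\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:boundary}]
(1) Near $\lambda_*$, \eqref{eq:schur} gives $|\zeta_{wv}|\asymp|G_{vv}|\asymp|1-\zeta_{wv}\zeta_{vw}|\asymp1$. Taking imaginary parts in \eqref{eq:schur},
\[
\tau=|\zeta|^2(1+\mathsf B\tau),\qquad K_{vv}=|G_{vv}|^2\Big(1+\sum_{w\sim v}\tau_{wv}\Big),
\]
where $\mathsf B$ is the nonbacktracking matrix on types of directed edges. It is irreducible, because $\cT$ covers a finite connected graph of minimum degree at least two which is not a cycle. So all the $\tau_{wv}$ and $K_{vv}$ are comparable to $T$. The bound $T\le C/\eta$ and the lower bound in the bulk follow from the continuity of $m$. For \eqref{eq:coercive}, write
\[
\tau_{wv}\,q_{wv}(\phi)=(\phi_w+\re\zeta_{wv}\,\phi_v)^2+\eta^2\tau_{wv}^2\phi_v^2
\]
and recall that $\eta\tau_{wv}\le C$.

Let $\mathsf p(z)$ be the Perron root of $|\zeta|^2\mathsf B$. It is continuous up to the real axis. Pairing the equation for $\tau$ with the left Perron vector gives $1-\mathsf p\asymp1/T$. Hence $\mathsf p=1$ at real points where $\im m>0$. Near $\lambda_*$ these points are dense in $\spec$, since the density of states has continuous density $\im m/\pi$ there and has support $\spec$. So $\mathsf p=1$ on $\spec$ near $\lambda_*$, and $T\to\infty$. The Perron root is Lipschitz in the $\log|\zeta_{wv}|$, and $|\zeta_{wv}'|\le\|G^{(v)}\delta_w\|^2\le CT$. Thus $|\nabla\mathsf p|\le C/(1-\mathsf p)$, so $(1-\mathsf p)^2$ is Lipschitz. This gives $T\ge c\eta^{-1/2}$ when $\re z\in\spec$.

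(2) Any limit point $\bar\tau$ of $\tau/T$ is a positive fixed vector of $|\zeta(\lambda_*)|^2\mathsf B$ with $\bE_o|G_{oo}|^2\sum_w\bar\tau_{wo}=1$. There is only one such vector, so the forms $Tq_{wv}$ converge. The form $\bar a_e$ is positive definite by \eqref{eq:dets}. If $\phi\in H_v$ and $\bar a_v(\phi)=0$, then $\phi_w=-\zeta_{wv}\phi_v$ for all $w$. So $0=r_v(\phi)=\phi_v/G_{vv}$, and $\phi=0$. Now
\[
TQ_v=Tr_v^2+T\eta^2\phi_v^2+\sum_wTq_{wv},\qquad T\to\infty,\qquad T\eta^2\to0.
\]
Hence $\Psi^z_{C_v}$ converges to the standard Gaussian on $(H_v,\bar a_v)$. The limiting edge covariances are invertible, so the Markov extensions converge as well.

(3) On $n_v^\perp$ we have $\phi_v=0$ and $\sum_w\phi_w=0$, and the form is $\sum_w\phi_w^2/\bar\tau_{wv}$. The vector $f_{vw}$ represents a multiple of the coordinate $\phi_w$ on this space. These coordinates span the dual space, and are pairwise linearly independent when $d_v\ge3$. For $w\ne w'$ their inner product is $-\bar\tau_{wv}\bar\tau_{w'v}/\sum_u\bar\tau_{uv}\ne0$.

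(4) At a vertex of degree $2$, both planes equal $H_v$. This gives the identification. Let $v=v_0,\dots,v_n=v'$ be the path between a consecutive pair; its length is bounded because $\mathsf B$ is irreducible. Define polynomials by $p_0=0$, $p_1=1$ and $p_{j+1}=\lambda p_j-p_{j-1}$. Solutions of the eigenvalue equation satisfy
\be\label{eq:transfer}
\phi_{v'}=p_n(\lambda)\phi_{v_1}-p_{n-1}(\lambda)\phi_v.
\ee
So $n_v$ and $n_{v'}$ are parallel exactly when $p_n(\lambda_*)=0$. In that case $|p_{n-1}(\lambda_*)|=1$.

Suppose all pairs are parallel. We construct an eigenfunction which vanishes at branching vertices and is a multiple of $(p_j(\lambda_*))_j$ on each path. At one branching vertex, choose amplitudes that sum to zero and are not all zero. At each later one, divide the negative of the incoming amplitude equally among the outgoing paths, of which there are at least two. The sum of squared amplitudes at least halves in each generation. So $\lambda_*$ is an eigenvalue of $A_\cT$, contradicting $\lambda_*\notin\fS$.

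Finally, let $\lambda$ be split and not a zero of any of the finitely many $p_n$ that occur. Then all consecutive pairs are uncorrelated. By \eqref{eq:transfer} and the eigenvalue equation at a branching vertex, $\lambda=\sum p_{n-1}(\lambda)/p_n(\lambda)$, where the sum is over the paths leaving that vertex. The right side is rational and vanishes at infinity, so there are finitely many solutions. If all degrees are at least $3$, then every $n$ equals $1$. In that case $\lambda=0$, and adjacent types lie in different classes.
\end{proof}

\section{Sharpness}
\begin{proof}[Proof of Proposition \ref{prop:sharp}]
(1) By (G3), for small $c$ there is a vertex $o$ whose ball of radius $n=\lfloor c\log N\rfloor$ is a tree with at most $\sqrt N$ vertices. Identify it with a ball in $\cT$, and write $|w|$ for the distance to $o$. If $v$ is the parent of $w$, then $G_{ow}=-\zeta_{wv}G_{ov}$. At a real $\lambda$ in the bulk, $\im\zeta=|\zeta|^2\mathsf B\im\zeta$. So $\sum_{|w|=j}|G_{ov}|^2\im\zeta_{wv}$ does not depend on $j$, and $\sum_{|w|=j}|G_{ow}|^2\asymp1$. The vector
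\[
\phi_w=\min(|w|,n-|w|)_+\,G_{ow}(\lambda)
\]
therefore satisfies $\|\phi\|^2\ge cn^3$ and $\|(A-\lambda)\phi\|^2\le Cn$. Normalize the larger of its real and imaginary parts. Its planted component has norm $O(N^{-1/4})$. Removing that component and normalizing again gives $\psi$.

(2) The edges between the two types form disjoint lines in $\cT$. Let $X=0$ on type $1$. On type $2$, let $X$ alternate between $1$ and $-1$ along each line, with independent uniform signs for different lines. Then $AX=0$. In $\cG$, the same edges form disjoint cycles, and by (G3) only $o(N)$ vertices lie on short ones. Cut the long cycles into arcs of slowly growing length, and place the pattern on each arc with an independent sign. This shows that $X$ is typical.

Restricting the pattern to a long segment of one line shows that $0\in\spec$. Suppose $\phi\in\ell^2$ and $A\phi=0$. The equations at type $2$ make $|\phi|$ constant on the type $1$ vertices of each line, so $\phi$ vanishes on type $1$. The equations at type $1$ then do the same for type $2$.

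(3) As in the proof of Proposition \ref{prop:entropy}, $\distr(W_\cG/\sqrt T)$ converges to $\Psi^z$. Letting $z\to0$ shows that $\Psi^0$ is typical. Multiplication by the indicator of one type preserves typicality, and on a bipartite graph it also preserves the equation $AX=0$.
\end{proof}

\end{document}
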